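# Manifold Identification with Polylogarithmically Many Linear Systems: Diagonally Dominant Problems, Optimal Stopping, and Gittins Indices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Obstacle problems, flow diffusion and optimal stopping each combine a diagonally dominant linear operator with a separable convex regularizer. Newton-type methods reduce them to linear systems, but the known bounds on the number of systems are polynomial in the dimension $n$ or in the conditioning. For symmetric M-matrices, the best bound we know of with logarithmic dependence on the conditioning is $\tilde O(n^{1/3})$. We show that $O(\log^2(R/(\alpha\epsilon)))$ systems, each solved to low precision, give accuracy $\epsilon$. Here $\alpha$ is the margin of diagonal dominance and $R$ bounds the initial distance. The bound does not involve $n$, needs neither symmetry nor a sign pattern, and holds for every separable convex regularizer. One final proximal step identifies the active manifold of a nearby problem, and of the given problem under nondegeneracy. Consequently, optimal stopping with polynomial horizon and accuracy is in NC, and $\ell_2$-norm flow diffusion can be solved in nearly linear work and polylogarithmic depth. By eliminating variables on the identified manifold, we also compute all Gittins indices of an $n$-state chain to high accuracy in $\tilde O(n^\omega)$ operations. A smaller exponent would give a faster algorithm for counting triangles.

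**Keywords.** Manifold identification · Inexact Newton method · Linear complementarity · Optimal stopping · Gittins index · Parallel algorithms

## 1 Introduction

The subject of this paper is the regularized linear problem

$$0\in Mx-b+\partial\Psi(x),\qquad \Psi(x)=\sum_{i=1}^n\psi_i(x_i).\tag{1}$$

Each $\psi_i$ is convex, proper and lower semicontinuous, and $M\in\mathbb R^{n\times n}$ satisfies, for some $\alpha>0$,

$$M_{ii}\le 1,\qquad M_{ii}-\sum_{j\ne i}|M_{ij}|\ge\alpha\qquad\text{for all } i.\tag{2}$$

For symmetric $M$, (1) is the optimality condition for minimizing $\frac12x^\top Mx-b^\top x+\Psi(x)$. This case contains discrete obstacle problems and $\ell_1$-regularized PageRank, and flow diffusion [13] is a limit of it. The main nonsymmetric case is optimal stopping of a Markov chain with transition matrix $P$ and discount $\gamma$. Its Bellman equation

$$x=\max\{h,\;b+\gamma Px\}\tag{3}$$

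is (1) with $M=I-\gamma P$, $\alpha=1-\gamma$, and $\Psi$ the indicator of $\{x\ge h\}$.

When $\Psi=0$, (1) is a single linear system, which can be solved in polylogarithmic parallel time. It is natural to ask how many such systems the regularizer costs. Interior-point methods need $\tilde O(\sqrt n)$ [27], and Vladu [31] reduced this to $\tilde O(n^{1/3})$ for nonnegativity constraints and symmetric M-matrices. To our knowledge, it has remained open whether any power of $n$ is necessary. The difficulty lies in finding the active set, which the usual methods may uncover one index at a time.

**Example 1.** Let $\gamma=1-1/(2n)$ and consider

$$x_1=\max\{0,1\},\qquad x_i=\max\{0,\;\gamma x_{i-1}-1/(4n)\},\quad i=2,\dots,n.$$

Every coordinate of the solution is at least $\gamma^n-1/4\ge1/4$, so the problem is far from degenerate. Start proximal gradient or policy iteration at zero. Coordinate $i$ stays at zero until coordinate $i-1$ is positive, so both methods need $n$ iterations. ∎

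The last step of our method uses an idea of Lee [21]. He showed that a rough solution of a regularized quadratic subproblem identifies the active manifold if the solver ends with a proximal step, because that step turns a small distance into a small subgradient. From then on, the work reduces to linear systems.

We run inexact Newton steps on a smoothed problem and apply the proximal mapping only once. We call the method *smoothed Newton continuation* (SNC). Our results are as follows.

- SNC solves (1) with $O(\log^2(R/(\alpha\epsilon)))$ linear systems (Theorem 1). Its output is the exact solution for a nearby right-hand side. Under nondegeneracy it identifies the active manifold (Theorem 2). For Example 1 this takes $O(\log^2n)$ systems.
- The two M-matrix problems of [31] need only polylogarithmically many systems (Corollary 1). Optimal stopping is in NC for polynomial parameters, and flow diffusion has nearly linear work and polylogarithmic depth (Corollary 2).
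- All Gittins indices can be computed to accuracy $\epsilon$ in $O(n^\omega\log^3(2/((1-\gamma)\epsilon)))$ operations (Theorem 3). This task is at least as hard as counting triangles (Theorem 4).

Here $\omega>2$ is any constant such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations.

### 1.1 Related Work

For M-matrices and nonnegativity constraints, pivoting [7], the primal-dual active set method [18] and policy iteration [3] terminate finitely, with bounds linear in $n$ on the number of systems. Proximal gradient identifies the active manifold, in the sense of [22], in a number of iterations proportional to the condition number [25].

The closest result to Theorem 1 is Vladu's [31]. It also gives flow diffusion with depth $\tilde O(n^{1/3})$ and work $\tilde O(n^{1/3}m)$ on graphs with $m$ edges. Chen, Peng and Wang [9] solve flow diffusion sequentially in time $O(m\log^8n\log(1/\epsilon))$ by recursive preconditioning. Their dependence on $\epsilon$ is better than ours, while we obtain polylogarithmic depth. Recent work on PageRank [23, 32, 33] seeks running times independent of the graph size, which we do not address.

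Several of our tools are known. Sigmoid smoothing of complementarity problems is due to Chen and Mangasarian [8]. Burke and Xu [6] bound the iterations of a related continuation method polynomially in a condition measure. The inequality between the second and third derivatives of the logistic loss was exploited by Bach [2], and Newton steps measured in $\ell_\infty$ underlie fast matrix scaling [1, 11]. The new ingredient is to measure each residual against the dominance margin of the corresponding row of the Jacobian. The smoothed regularizer is strongly nonlinear only in rows where it also enlarges that margin. The region of fast convergence therefore does not shrink with $n$ or $\alpha$.

The restriction to stopping decisions matters. Every language in P has a public-coin interactive proof with a logarithmic-space, polynomial-time verifier [16]. The configurations of that verifier form a Markov decision process, so general decision processes are P-hard even at constant accuracy.

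Gittins indices [15] are classically computed in $O(n^3)$ operations by pivoting or by eliminating one state at a time [24, 28, 29]. Gast, Gaujal and Khun [14] reached $O(n^{2.5286})$. Those algorithms are exact, and [14] also covers Whittle indices, whereas ours depends logarithmically on the accuracy. We combine state elimination with bisection on thresholds, as used for Markov random fields in [19]. For the sequential bound at the current value of $\omega$, a fast linear programming solver [10] could take the place of SNC, but it would not give polylogarithmic depth.

### 1.2 Outline

Section 2 presents SNC and collects elementary facts. Section 3 bounds the number of linear systems, proves identification, and derives the parallel results. Section 4 treats Gittins indices, and Section 5 concludes. Two proofs are deferred to the appendices.

## 2 Preliminaries

Throughout, $\|\cdot\|$ is the $\ell_\infty$ norm or its operator norm. Absolute values and inequalities between vectors are componentwise. By (2), $\|M\|\le2$ and $\|I-M\|\le1-\alpha$. The mapping $\operatorname{prox}_\Psi$ acts on each coordinate separately and is 1-Lipschitz there. Hence

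$$\mathcal T(x):=\operatorname{prox}_\Psi(x-Mx+b)$$

is a $(1-\alpha)$-contraction, and its fixed point $x^*$ is the unique solution of (1).

We are given a point $x^0$, a subgradient $v^0\in\partial\Psi(x^0)$, and a number $R\ge\|b-Mx^0-v^0\|/\alpha$. Translating the variable by $x^0$ and moving $v^0$ from $\Psi$ into $b$, we may assume

$$0\in\partial\Psi(0),\qquad \|b\|\le\alpha R.$$

Then $\|\mathcal T(0)\|\le\alpha R$, so $\|x^*\|\le R$. The optimal subgradient $v^*:=b-Mx^*$ satisfies $\|v^*\|\le3R$.

Let $g_i(t)$ be the right derivative of $\psi_i$ at $t$, clipped to $[-3R,3R]$. It is taken to be $-3R$ to the left of the domain and $3R$ to the right. The function $g_i$ is nondecreasing and right-continuous, and

$$g_i(x_i^*-)\le v_i^*\le g_i(x_i^*).\tag{4}$$

Its Stieltjes measure $\nu_i$ has mass at most $6R$. We access $\psi_i$ only through values of $g_i$ and one proximal evaluation.

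### 2.1 Algorithmic Framework

Let $\sigma(z)=1/(1+e^{-z})$. For a width $\delta>0$, define

$$\varphi_{i,\delta}(t):=g_i(-\infty)+\int\sigma\Big(\frac{t-s}{\delta}\Big)\,d\nu_i(s).$$

The smoothed residual and its weights are

$$F_\delta(x)_i:=(Mx-b)_i+\varphi_{i,\delta}(x_i),\qquad \rho_\delta(x)_i:=\alpha\delta+\delta\varphi'_{i,\delta}(x_i).$$

Row $i$ of the Jacobian of $F_\delta$ has dominance margin at least $\rho_\delta(x)_i/\delta$. The algorithm maintains the invariant

$$|F_\delta(x)|\le\tfrac14\rho_\delta(x).\tag{5}$$

Fix an accuracy $\epsilon\in(0,R]$ and put

$$\ell:=\Big\lceil2\ln\frac{1200R}{\alpha\epsilon}\Big\rceil,\qquad K:=100\ell .$$

The integrals are replaced by sums. With $t_j=x_i+j\delta/100$ and $a_j=g_i(t_j)-g_i(t_{j-1})$, let

$$\tilde\varphi_i:=g_i(t_{-K})+\sum_{j=1-K}^{K}\sigma\Big(\frac{-j}{100}\Big)a_j,\qquad d_i:=\frac1\delta\sum_{j=1-K}^{K}\sigma'\Big(\frac{-j}{100}\Big)a_j.\tag{6}$$

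The coefficients in (6) do not depend on the iterate. They may be rounded to nonnegative rationals with error at most $e^{-\ell}/2$. The Newton direction $p$ only has to satisfy

$$\big|\big((M+\operatorname{diag}(d))p+Mx-b+\tilde\varphi\big)_i\big|\le\frac{\delta(\alpha+d_i)}{60}\qquad\text{for all } i.\tag{7}$$

> **Algorithm 1: SNC**
>
> 1. Set $x\leftarrow0$ and $\delta\leftarrow16R/\alpha$.
> 2. While $\delta>\epsilon/(\ell+1)$:
>    - compute $\tilde\varphi$ and $d$ from (6), and find $p$ satisfying (7);
>    - set $x\leftarrow x+p$ and $\delta\leftarrow\delta\big/\big(1+\frac1{20\ell}\big)$.
> 3. Return $\hat x:=\mathcal T(x)$ and $\hat b:=b+(I-M)(x-\hat x)$.

### 2.2 Basic Properties

We use the following standard consequence of diagonal dominance [30]. If $A_{ii}-\sum_{j\ne i}|A_{ij}|\ge m_i$ for all $i$, and $i$ maximizes $|p_i|$, then

$$\operatorname{sign}(p_i)\,(Ap)_i\ge m_i\|p\|.\tag{8}$$

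Since $|\sigma''|\le\sigma'$, for all $z$ and $u$ we have

$$e^{-|u|}\le\frac{\sigma'(z+u)}{\sigma'(z)}\le e^{|u|},\qquad|\sigma(z+u)-\sigma(z)|\le(e^{|u|}-1)\,\sigma'(z).\tag{9}$$

Integrating against $\nu_i$ gives

$$e^{-|u|}\varphi'_{i,\delta}(t)\le\varphi'_{i,\delta}(t+u\delta)\le e^{|u|}\varphi'_{i,\delta}(t).\tag{10}$$

For $|z|\ge\ell$, both $\sigma'(z)$ and $\sigma(-|z|)=1-\sigma(|z|)$ are at most $e^{-\ell}$.

Every width used by SNC is at least $\epsilon/(2(\ell+1))$. Also, $e^{\ell/2}$ is at least both $\ell+1$ and $1200R/(\alpha\epsilon)$. So for every such width,

$$6Re^{-\ell}\le\alpha\delta/100.\tag{11}$$

**Lemma 1.** *The quantities in (6) satisfy $d_i\ge0$ and*

$$|\tilde\varphi_i-\varphi_{i,\delta}(x_i)|\le\frac{\rho_\delta(x)_i}{50},\qquad \delta\,|d_i-\varphi'_{i,\delta}(x_i)|\le\frac{\rho_\delta(x)_i}{50}.$$

*Proof.* Nonnegativity is clear. Write $z=(x_i-s)/\delta$.

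For $s\in(t_{j-1},t_j]$, (6) replaces $z$ by $-j/100$, a change of at most $1/100$. By (9), this alters each of $\sigma(z)$ and $\sigma'(z)$ by at most $0.011\sigma'(z)$. The resulting error is at most $0.011\,\delta\varphi'_{i,\delta}(x_i)$.

For $s\notin(t_{-K},t_K]$ we have $|z|\ge\ell$, and each integrand is altered by at most $e^{-\ell}$. By (11), these tails and the rounding of the coefficients together contribute at most $0.015\,\alpha\delta$. The total is below $\rho_\delta(x)_i/50$. ∎

## 3 Manifold Identification of SNC

We first show that one inexact Newton step improves (5) by a constant factor.

**Lemma 2.** *If $x$ satisfies (5) and $p$ satisfies (7), then $|F_\delta(x+p)|\le0.13\,\rho_\delta(x+p)$.*

*Proof.* Write $\rho=\rho_\delta(x)$, $A=M+\operatorname{diag}(d)$, and $\tilde F=Mx-b+\tilde\varphi$. Lemma 1 gives $|\tilde F-F_\delta(x)|\le0.02\rho$ and

$$0.98\rho_i\le\delta(\alpha+d_i)\le1.02\rho_i.$$

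Thus (7) implies $|Ap+\tilde F|\le0.02\rho$, and with (5) we get $|Ap|\le0.29\rho$. Row $i$ of $A$ has margin at least $\alpha+d_i\ge0.98\rho_i/\delta$, so (8) yields

$$\|p\|\le\frac{0.29}{0.98}\,\delta\le0.3\,\delta.$$

Abbreviating $\varphi=\varphi_{i,\delta}$, we decompose

$$\begin{aligned}F_\delta(x+p)_i={}&(Ap+\tilde F)_i+(F_\delta(x)-\tilde F)_i+(\varphi'(x_i)-d_i)p_i\\&+\big[\varphi(x_i+p_i)-\varphi(x_i)-\varphi'(x_i)p_i\big].\end{aligned}$$

The first three terms are at most $0.02\rho_i$, $0.02\rho_i$ and $0.006\rho_i$ in absolute value. By (10), the last is at most

$$\delta\varphi'(x_i)\int_0^{0.3}(e^u-1)\,du\le0.05\rho_i.$$

Hence $|F_\delta(x+p)|\le0.096\rho$. Again by (10), $\rho\le e^{0.3}\rho_\delta(x+p)$, and $0.096\,e^{0.3}<0.13$. ∎

The slack just gained pays for reducing the width.

**Lemma 3.** *Let $\delta$ satisfy (11) and let $\delta'=\delta/(1+\frac1{20\ell})$. If $|F_\delta(x)|\le0.13\rho_\delta(x)$, then $|F_{\delta'}(x)|\le\frac14\rho_{\delta'}(x)$.*

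*Proof.* Fix $i$ and write $\rho_i=\rho_\delta(x)_i$, $z=(x_i-s)/\delta$ and $z'=(x_i-s)/\delta'$.

If $|z|\le\ell$, then $|z'-z|\le1/20$, and (9) gives

$$|\sigma(z')-\sigma(z)|\le0.052\,\sigma'(z),\qquad\sigma'(z')\ge0.95\,\sigma'(z).$$

If $|z|>\ell$, then $z'$ has the same sign as $z$ and a larger modulus. In that case both $|\sigma(z')-\sigma(z)|$ and $\sigma'(z)$ are at most $e^{-\ell}$.

Now integrate against $\nu_i$, using (11) and $\int\sigma'(z)\,d\nu_i=\rho_i-\alpha\delta$. We obtain

$$|F_{\delta'}(x)_i-F_\delta(x)_i|\le0.052(\rho_i-\alpha\delta)+0.01\alpha\delta\le0.052\rho_i,$$

$$\rho_{\delta'}(x)_i\ge0.95\alpha\delta+0.95(\rho_i-\alpha\delta-0.01\alpha\delta)\ge0.94\rho_i.$$

The claim follows from $(0.13+0.052)/0.94<1/4$. ∎

Next, the invariant controls the distance to the solution of the unsmoothed problem.

**Lemma 4.** *If (5) and (11) hold, then $\|x-x^*\|\le(\ell+1)\delta$.*

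*Proof.* Suppose not, and let $i$ maximize $|x_i-x_i^*|$. Assume that $x_i-x_i^*>(\ell+1)\delta$. The other sign is symmetric and uses the left inequality in (4).

Write $\varphi=\varphi_{i,\delta}$. Every $s\le x_i^*$ satisfies $(x_i-\delta-s)/\delta\ge\ell$. Hence, by (4) and (11),

$$\varphi(x_i-\delta)\ge g_i(x_i^*)-6Re^{-\ell}\ge v_i^*-0.01\alpha\delta.$$

By (10), $\varphi(x_i)-\varphi(x_i-\delta)\ge(1-e^{-1})\delta\varphi'(x_i)$. By (8), $(M(x-x^*))_i\ge\alpha(\ell+1)\delta$. Adding these estimates gives

$$F_\delta(x)_i=(M(x-x^*))_i-v_i^*+\varphi(x_i)\ge\alpha\delta+0.6\,\delta\varphi'(x_i)>\tfrac14\rho_\delta(x)_i,$$

which contradicts (5). ∎

We can now prove the main result. Its last assertion uses the proximal step in the manner of [21].

**Theorem 1.** *Assume (2), and let $\epsilon\in(0,R]$. Algorithm 1 stops after at most*

$$22\,\ell^2=O\Big(\log^2\frac{2R}{\alpha\epsilon}\Big)$$

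*iterations. Each iteration makes $O(\ell)$ independent evaluations of every $g_i$ and solves one system, with matrix $M$ plus a nonnegative diagonal, to the precision (7). The output satisfies*

$$\|\hat x-x^*\|\le\epsilon,\qquad\|\hat b-b\|\le2\epsilon,\qquad0\in M\hat x-\hat b+\partial\Psi(\hat x).$$

*Proof.* Initially $|F_\delta(0)_i|\le\alpha R+3R\le\alpha\delta/4$, so (5) holds. Lemmas 2 and 3 show that every iteration preserves it.

Each iteration lowers $\ln\delta$ by at least $1/(21\ell)$. The initial width divided by the stopping threshold is $16R(\ell+1)/(\alpha\epsilon)\le e^\ell$. So there are at most $21\ell^2+1$ iterations.

At termination, Lemma 4 gives $\|x-x^*\|\le\epsilon$. Since $\mathcal T$ is a contraction fixing $x^*$, also $\|\hat x-x^*\|\le\epsilon$. It follows that $\|\hat b-b\|\le\|x-\hat x\|\le2\epsilon$. Finally, the optimality condition of the proximal step reads

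$$\partial\Psi(\hat x)\ni x-Mx+b-\hat x=\hat b-M\hat x.\qquad∎$$

For (3), the rule that stops where $\hat x_i=h_i$ is exactly optimal for the running reward $\hat b$. It therefore loses at most $4\epsilon/(1-\gamma)$ on the given problem.

We turn to exact identification. Let every $\psi_i$ be piecewise linear, with $q$ breakpoints in total, counting the endpoints of the domains. The active manifold fixes each coordinate of $x^*$ that lies at a breakpoint and keeps each other coordinate in its open linear piece.

The kinks of $\operatorname{prox}_{\psi_i}$ are the finite endpoints of the intervals $t+\partial\psi_i(t)$, where $t$ is a breakpoint. Put $z^*=x^*+v^*$, and let $\Delta$ be the least distance from some $z_i^*$ to a kink of $\operatorname{prox}_{\psi_i}$. The condition $\Delta>0$ is the usual nondegeneracy condition $v^*\in\operatorname{relint}\partial\Psi(x^*)$.

**Theorem 2.** *Assume (2), and let the $\psi_i$ be piecewise linear.*

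1. *If $\epsilon<\Delta$, then $\hat x$ lies on the active manifold, and one further linear system gives $x^*$ exactly.*
2. *If the $b_i$ are independent random variables with densities at most $1/s$, then $\Pr(\Delta\le t)\le8qt/s$ for all $t>0$.*

*Proof.* For the first part, let $x$ be the last Newton iterate and $z=x-Mx+b$. Then $\|z-z^*\|\le\|I-M\|\,\epsilon<\Delta$. So $z_i$ and $z_i^*$ lie in the same affine piece of $\operatorname{prox}_{\psi_i}$ for every $i$, and $\hat x$ lies on the active manifold.

Let $B$ be the set of fixed coordinates, $U$ its complement, and $\xi_U$ the slopes of the identified pieces. Then $x_B^*=\hat x_B$ and

$$M_{UU}x_U^*=b_U-\xi_U-M_{UB}\hat x_B.$$

The matrix $M_{UU}$ is nonsingular by (2).

For the second part, increase $b_i$ by $\tau>0$, and let $y$ and $u$ be the resulting changes in $x^*$ and $v^*$. Then $My+u=\tau e_i$, and $y_ju_j\ge0$ for all $j$ by monotonicity of $\partial\psi_j$.

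If $y=0$, then $z_i^*$ increases by $\tau$. Otherwise, apply (8) at a coordinate maximizing $|y_j|$. It shows that this coordinate is $i$ and that $y_i>0$. Hence $u_i\ge0$ and $\tau\le2y_i+u_i$.

In both cases $z_i^*$ increases by at least $\tau/2$. Conditionally on the other entries of $b$, it is therefore within $t$ of a given kink with probability at most $4t/s$. There are at most $2q$ kinks. ∎

Thus randomly perturbed problems are solved exactly, with high probability, by polylogarithmically many systems.

### 3.1 H-Matrices and Parallel Complexity

Let $\langle M\rangle$ have the diagonal of $M$ and off-diagonal entries $-|M_{ij}|$. A matrix with positive diagonal is an H-matrix if $\langle M\rangle$ is invertible with a nonnegative inverse. Nonsingular M-matrices are examples.

**Corollary 1.** *Let $M$ be an H-matrix with $0<M_{ii}\le1$. Put $\kappa=\|\langle M\rangle^{-1}\|$ and $r_0=\|b-Mx^0-v^0\|$. Then (1) can be solved to accuracy $\epsilon\le r_0$ with $O(\log^2(2\kappa r_0/\epsilon))$ linear systems.*

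*In particular, let $M$ be a symmetric M-matrix with eigenvalues in $[1/\kappa_2,1]$, and let $\epsilon\in(0,1)$. Then $O(\log^2(2n\kappa_2/\epsilon))$ systems suffice for each of the following tasks:*

1. *minimizing $\frac12x^\top Mx-b^\top x$ over $x\ge0$ to additive error $\epsilon\|b\|^2$;*
2. *finding $x>0$ with $|x_i(Mx)_i-1|\le\epsilon$ for all $i$.*

*Proof.* Solve $\langle M\rangle w=\mathbf 1$. Then $1\le w_i\le\kappa$. With $W=\operatorname{diag}(w)/\kappa$, the matrix $WMW$ satisfies (2) with $\alpha=\kappa^{-2}$. The substitution $x=Wx'$ turns (1) into the same problem with data $WMW$, $Wb$ and $\Psi(W\cdot)$. Since $\|W\|\le1$, we may take $R=\kappa^2r_0$, and errors do not grow when we map back. Theorem 1 gives the first claim.

In the symmetric case, $\kappa\le\sqrt n\,\kappa_2$. For task 1, note that $\hat b-b$ is a subgradient of the regularized objective at $\hat x$. So accuracy $\epsilon'$ in Theorem 1 gives objective error at most

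$$(\hat b-b)^\top(\hat x-x^*)\le2n\epsilon'^2.\tag{12}$$

For task 2, take $\psi_i=-\ln$, $b=0$ and $x^0=\mathbf 1$. The solution satisfies $x_i^*(Mx^*)_i=1$, so $x^{*\top}Mx^*=n$ and $\|x^*\|_2^2\le n\kappa_2$. Accuracy $\epsilon/\operatorname{poly}(n\kappa_2)$ therefore suffices. The output is positive because it lies in the domain of $\Psi$. ∎

These are the two problems for which [31] needs $\tilde O(n^{1/3})$ iterations. Inserting parallel linear solvers gives the next result, which is proved in Appendix A.

**Corollary 2.**

1. *Let $M$ satisfy (2), let the $\psi_i$ be piecewise linear, and let all data be rational with total length $N$. Then (1) can be solved to accuracy $\epsilon$ deterministically, with polynomial work and depth $\operatorname{polylog}(NR/(\alpha\epsilon))$. In particular, (3) is in NC when $1/(1-\gamma)$, $1/\epsilon$, $\|b\|$ and $\|h\|$ are polynomially bounded.*
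2. *Let $M$ satisfy (2) and be symmetric with $m$ nonzeros, and count each evaluation of $g_i$ or $\operatorname{prox}_{\psi_i}$ as one operation. With high probability, (1) can be solved to accuracy $\epsilon$ in work $m\operatorname{polylog}(nR/(\alpha\epsilon))$ and depth $\operatorname{polylog}(nR/(\alpha\epsilon))$.*
3. *Let $L$ be the Laplacian of a connected simple graph with $m$ edges and weights in $[1/U,1]$. Let $\mathbf 1^\top b\le0$ and $\epsilon\in(0,1)$. With high probability, the flow diffusion problem $\min_{x\ge0}\frac12x^\top Lx-b^\top x$ can be solved to relative error $\epsilon$ in work $m\operatorname{polylog}(nU/\epsilon)$ and depth $\operatorname{polylog}(nU/\epsilon)$.*

**Remark 1.** A power of $\log(1/\epsilon)$ in the depth is unavoidable unless $\mathrm{NC}=\mathrm P$. Number the nodes of a NOR circuit topologically from $1$ to $n$. For an input node $k$ with bit $\beta_k$, impose $x_k=\max\{0,4^{-k}\beta_k\}$. For a gate $k$ with inputs $i$ and $j$, impose

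$$x_k=\max\{0,\;4^{-k}-4^{i-k}x_i-4^{j-k}x_j\}.$$

This is an instance of (1) with $\alpha=1/2$, and by induction $4^kx_k^*$ is the value of node $k$. Accuracy $4^{-n}/3$ therefore evaluates the circuit, which is a P-complete task [17].

## 4 An Efficient Method for Gittins Indices in Matrix Multiplication Time

Let $(X_t)$ be a Markov chain on $n$ states, with rewards $r\in[0,1]^n$ and discount $\gamma\in(0,1)$. The Gittins index of state $i$ is

$$G_i=\sup_{\tau\ge1}\frac{\mathbb E_i\sum_{t<\tau}\gamma^tr(X_t)}{\mathbb E_i\sum_{t<\tau}\gamma^t},$$

where $\tau$ ranges over stopping times. We identify the continuation set at one threshold, eliminate the variables on which the problem has become linear, and recurse.

Nondegeneracy cannot be assumed here, since an index may be arbitrarily close to the threshold. Theorem 1 removes this difficulty, because the set it returns is exactly correct for slightly different rewards.

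An *instance* is a triple $(P,r,c)$ with $P\ge0$, $P\mathbf 1\le\gamma\mathbf 1$ and $c\ge\mathbf 1$. For $\lambda\in\mathbb R$, let $x(\lambda)$ be the unique solution of

$$x=\max\{0,\;r-\lambda c+Px\}.\tag{13}$$

The right-hand side is a monotone contraction. So $x(\lambda)$ is continuous and nondecreasing as a function of the vector $r-\lambda c$. The *index* of state $i$ is $\min\{\lambda:x_i(\lambda)=0\}$.

The given chain corresponds to $c=\mathbf 1$, with $P$ equal to $\gamma$ times the transition matrix. In that case $x_i(\lambda)=\sup_{\tau\ge0}\mathbb E_i\sum_{t<\tau}\gamma^t(r(X_t)-\lambda)$, which is positive exactly when $\lambda<G_i$. The two definitions therefore agree.

For a partition $(S,T)$ of the states, define the nonnegative linear map

$$Eu:=u_T+P_{TS}(I-P_{SS})^{-1}u_S.$$

The *restricted* instance on $S$ is $(P_{SS},r_S,c_S)$. The *reduced* instance on $T$ is $(P',Er,Ec)$, where

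$$P':=P_{TT}+P_{TS}(I-P_{SS})^{-1}P_{ST}.$$

Since $P_{ST}\mathbf 1\le(I-P_{SS})\mathbf 1$, we have $P'\mathbf 1\le P_{TT}\mathbf 1+P_{TS}\mathbf 1\le\gamma\mathbf 1$. Also $Ec\ge c_T\ge\mathbf 1$, so this is again an instance. Direct substitution gives

$$E(\mathbf 1-P\mathbf 1)=\mathbf 1-P'\mathbf 1.\tag{14}$$

Fix $\epsilon\in(0,1/2]$ and put $D=\lceil\log_2(1/\epsilon)\rceil$, $\eta=\epsilon/(4D)$ and $H=1/(1-\gamma)$. We call the following procedure on the given chain with $a=j=0$. Calls on an empty set of states are skipped.

> **Algorithm 2: Split$(P,r,c,a,j)$**
>
> 1. Set $\mu\leftarrow a+2^{-j-1}$. If $j=D$, output $\mu$ for every state and return.
> 2. Apply SNC to (13) at $\lambda=\mu$, with $M=I-P$, $b=r-\mu c$, $\alpha=1/H$, $R=3H^2$ and accuracy $\eta/2$.
> 3. Set $r\leftarrow r+\hat b-b$ and $S\leftarrow\{i:\hat x_i>0\}$. Let $T$ be the complement of $S$.
> 4. Call Split on the restricted instance with $(\mu,j+1)$, and on the reduced instance with $(a,j+1)$.

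### 4.1 Correctness and Running Time

The second part of the next lemma is a block form of the state elimination in [28, 29].

**Lemma 5.** *The following hold for every instance.*

1. *Changing $r$ by at most $\eta$ in norm changes each index by at most $\eta$.*
2. *Let $S=\{i:x_i(\mu)>0\}$ and let $T$ be its complement. States in $S$ have index greater than $\mu$ and keep their indices in the restricted instance. States in $T$ have index at most $\mu$ and keep their indices in the reduced instance.*

*Proof.* Let $x'(\lambda)$ be the solution for the changed rewards. Since $c\ge\mathbf 1$, monotonicity gives $x(\lambda+\eta)\le x'(\lambda)\le x(\lambda-\eta)$. This proves the first part.

In the second part, the comparisons with $\mu$ follow from the definition of the index.

For $\lambda\ge\mu$ we have $x_T(\lambda)=0$, so $x_S(\lambda)$ solves (13) for the restricted instance. The indices in $S$ exceed $\mu$, so they are determined by these values of $\lambda$.

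For $\lambda\le\mu$ we have $x_S(\lambda)>0$, and hence

$$x_S(\lambda)=(I-P_{SS})^{-1}\big(r_S-\lambda c_S+P_{ST}x_T(\lambda)\big).$$

Substituting this into the rows of $T$ shows that $x_T(\lambda)$ solves (13) for the reduced instance. Both solutions vanish at $\mu$, and thus also for $\lambda>\mu$. They agree for all $\lambda$, so the indices agree. ∎

**Theorem 3.** *Algorithm 2 computes every Gittins index to additive error $\epsilon$ in*

$$O\Big(n^\omega\log\frac1\epsilon\;\log^2\frac{1}{(1-\gamma)\epsilon}\Big)$$

*arithmetic operations. With polynomially many processors, it can be run in arithmetic depth $\operatorname{polylog}(n/((1-\gamma)\epsilon))$.*

*Proof.* We claim that every call at depth $j$ has the following properties:

- (i) $c\le H(\mathbf 1-P\mathbf 1)$ and $|r|\le(1+j\eta)c$;
- (ii) the index of each state is within $j\eta$ of its Gittins index in the given chain;
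- (iii) all indices lie in $[a-j\eta,\;a+2^{-j}+j\eta]$.

They hold at depth zero. Suppose that they hold at depth $j<D$. By (i), $\|b\|\le3H$, so $R=3H^2$ is a valid choice.

By Theorem 1, step 3 changes $r$ by at most $\eta\mathbf 1\le\eta c$, and $\hat x$ is exactly $x(\mu)$ for the new rewards. Both parts of Lemma 5 therefore apply, and they give (ii) and (iii) for the two recursive calls. Property (i) is clearly preserved by restriction. It is preserved by reduction because of (14) and $E\ge0$.

At depth $D$, (ii) and (iii) bound the error of the output by $2^{-D-1}+2D\eta\le\epsilon$.

A call on $k$ states solves $O(\log^2(H/\epsilon))$ linear systems and forms one reduced instance. Each of these tasks costs $O(k^\omega)$ operations [5]. The calls at one depth involve disjoint sets of states, so they cost $O(n^\omega\log^2(H/\epsilon))$ in total. Summing over the $D$ depths gives the first bound.

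Calls at the same depth are independent, and a matrix can be inverted in arithmetic depth $O(\log^2n)$ with polynomially many processors [12]. This gives the second bound. ∎

### 4.2 A Matching Reduction

Triangles can be counted in $O(n^\omega)$ operations by matrix multiplication [20], and we know of no smaller exponent for dense graphs. The next result, proved in Appendix B, shows that improving the exponent in Theorem 3 would give one.

**Theorem 4.** *From a graph on $n$ vertices, one can construct in $O(n^2)$ operations a chain with $6n+1$ states and $\gamma=1/2$ with the following property. From its Gittins indices, known to an additive error of order $n^{-8}$, the number of triangles through every vertex can be recovered in $O(n)$ operations.*

## 5 Conclusions

For diagonally dominant problems, a separable convex regularizer costs only a polylogarithmic number of linear systems. The Newton steps need only low precision, and one proximal step at the end recovers the active manifold of a nearby problem. This removes the polynomial dependence on the dimension from the known iteration and depth bounds for M-matrix problems. It also yields all Gittins indices in matrix multiplication time.

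Our results are theoretical, and we have not optimized the constants. We do not know whether the square in Theorem 1 is needed, or whether Gittins indices can be computed exactly in $\tilde O(n^\omega)$ operations.

## References

1. Z. Allen-Zhu, Y. Li, R. Oliveira, A. Wigderson. Much faster algorithms for matrix scaling. FOCS, 2017.
2. F. Bach. Self-concordant analysis for logistic regression. Electron. J. Stat. 4, 2010.
3. O. Bokanowski, S. Maroso, H. Zidani. Some convergence results for Howard's algorithm. SIAM J. Numer. Anal. 47, 2009.
4. A. Borodin, S. Cook, N. Pippenger. Parallel computation for well-endowed rings and space-bounded probabilistic machines. Inform. Control 58, 1983.
5. J. Bunch, J. Hopcroft. Triangular factorization and inversion by fast matrix multiplication. Math. Comp. 28, 1974.
6. J. Burke, S. Xu. Complexity of a noninterior path-following method for the linear complementarity problem. J. Optim. Theory Appl. 112, 2002.
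7. R. Chandrasekaran. A special case of the complementary pivot problem. Opsearch 7, 1970.
8. C. Chen, O. Mangasarian. A class of smoothing functions for nonlinear and mixed complementarity problems. Comput. Optim. Appl. 5, 1996.
9. L. Chen, R. Peng, D. Wang. $\ell_2$-norm flow diffusion in near-linear time. FOCS, 2021. arXiv:2105.14629.
10. M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. J. ACM 68, 2021.
11. M. Cohen, A. Mądry, D. Tsipras, A. Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. FOCS, 2017.
12. L. Csanky. Fast parallel matrix inversion algorithms. SIAM J. Comput. 5, 1976.
13. K. Fountoulakis, D. Wang, S. Yang. $p$-norm flow diffusion for local graph clustering. ICML, 2020.
14. N. Gast, B. Gaujal, K. Khun. Testing indexability and computing Whittle and Gittins index in subcubic time. Math. Methods Oper. Res. 97, 2023.
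15. J. Gittins. Bandit processes and dynamic allocation indices. J. R. Stat. Soc. B 41, 1979.
16. S. Goldwasser, Y. Kalai, G. Rothblum. Delegating computation: interactive proofs for muggles. J. ACM 62, 2015.
17. R. Greenlaw, H. Hoover, W. Ruzzo. Limits to Parallel Computation. Oxford University Press, 1995.
18. M. Hintermüller, K. Ito, K. Kunisch. The primal-dual active set strategy as a semismooth Newton method. SIAM J. Optim. 13, 2002.
19. D. Hochbaum. An efficient algorithm for image segmentation, Markov random fields and related problems. J. ACM 48, 2001.
20. A. Itai, M. Rodeh. Finding a minimum circuit in a graph. SIAM J. Comput. 7, 1978.
21. C.-p. Lee. Accelerating inexact successive quadratic approximation for regularized optimization through manifold identification. Math. Program. 201, 2023. arXiv:2012.02522.
22. A. Lewis. Active sets, nonsmoothness, and sensitivity. SIAM J. Optim. 13, 2002.
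23. R.-H. Li, Q. Xu, Y. Yang, J. Zhou. Nearly optimal personalized PageRank computation. arXiv:2610.06959, 2026.
24. J. Niño-Mora. A $(2/3)n^3$ fast-pivoting algorithm for the Gittins index and optimal stopping of a Markov chain. INFORMS J. Comput. 19, 2007.
25. J. Nutini, M. Schmidt, W. Hare. "Active-set complexity" of proximal gradient: how long does it take to find the sparsity pattern? Optim. Lett. 13, 2019.
26. R. Peng, D. Spielman. An efficient parallel solver for SDD linear systems. STOC, 2014.
27. J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. Math. Program. 40, 1988.
28. I. Sonin. A generalized Gittins index for a Markov chain and its recursive calculation. Statist. Probab. Lett. 78, 2008.
29. J. Tsitsiklis. A short proof of the Gittins index theorem. Ann. Appl. Probab. 4, 1994.
30. J. Varah. A lower bound for the smallest singular value of a matrix. Linear Algebra Appl. 11, 1975.
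31. A. Vladu. Breaking the barrier of self-concordant barriers: faster interior point methods for M-matrices. STOC, 2025.
32. Z. Wei, M. Yang. A simple active-set method for PageRank-based local graph clustering. arXiv:2608.16339, 2026.
33. B. Zhou. Accelerated local algorithms for personalized and regularized PageRank. arXiv:2609.14918, 2026.

## Appendix A: Proof of Corollary 2

In any iteration, put $A=M+\operatorname{diag}(d)$ and $y=-(Mx-b+\tilde\varphi)$. Condition (7) holds whenever $\|Ap-y\|\le\alpha\delta/60$. We have $d_i\le6R/\delta$, and (5) with Lemma 1 gives $\|y\|\le\alpha\delta+6R$. Therefore $\|A\|/\alpha$ and $\|y\|/(\alpha\delta)$ are both at most $e^{O(\ell)}$.

**Part 1.** Rational linear systems can be solved exactly with polynomial work and depth polylogarithmic in their bit length [4, 12]. Solve $Ap=y$, and round $p$ to a dyadic grid whose mesh is the largest power of two not exceeding $\alpha\delta/(60\|A\|)$. The rounded vector satisfies (7). With rational coefficients in (6), all numbers then have length polynomial in $N$ and $\ell$ throughout the run. Each iteration has polylogarithmic depth, and there are $O(\ell^2)$ iterations. For (3), start from $x^0=h$ and $v^0=0$, so that $R=(\|b\|+2\|h\|)/(1-\gamma)$ is valid.

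**Part 2.** We use the following theorem of Peng and Spielman [26]. Let $A$ be positive definite and symmetric diagonally dominant, with $m$ nonzeros and condition number $\kappa$. Given $y$ and $\tau\in(0,1)$, their algorithm finds, with high probability, a vector $p$ with

$$\|p-A^{-1}y\|_A\le\tau\|A^{-1}y\|_A.$$

It takes work $m\operatorname{polylog}(n\kappa/\tau)$ and depth $\operatorname{polylog}(n\kappa/\tau)$.

Such a vector satisfies $\|Ap-y\|_2\le\tau\sqrt\kappa\,\|y\|_2$. Here $\kappa\le e^{O(\ell)}$, so $\tau=n^{-1/2}e^{-O(\ell)}$ ensures (7). Since (7) can be checked, a failed solve can be repeated. The rest of an iteration takes work $O(m+n\ell)$ and depth $O(\log(n\ell))$.

**Part 3.** Divide $L$ and $b$ by $2n$. Then $L_{ii}\le1/2$, and every weight is at least $u:=1/(2nU)$. Let $f$ be the objective and $f^*$ its optimal value. Put $\beta=\max_ib_i$. If $\beta\le0$, zero is optimal. Otherwise, optimizing over a single coordinate gives $f^*\le-\beta^2$.

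Subtracting $\min_ix_i$ from all entries of a feasible $x$ does not increase $f$. If $x$ has a zero entry, the Cauchy–Schwarz inequality along a path gives

$$\|x\|_2^2\le(n^2/u)\,x^\top Lx.$$

Hence a minimizer $\bar x$ with a zero entry exists. Optimality along its ray gives $f^*=-\frac12\bar x^\top L\bar x$.

Set $\alpha=\epsilon u/(2n^2)$ and $f_\alpha=f+\frac\alpha2\|\cdot\|_2^2$. Then

$$\min_{x\ge0}f_\alpha(x)\le f_\alpha(\bar x)\le(1-\epsilon/2)f^*.$$

Apply Part 2 with $M=L+\alpha I$, $x^0=0$, $v^0=\min\{b,0\}$, $R=\beta/\alpha$, and accuracy $\beta\sqrt{\epsilon/(4n)}$. For these parameters, $\ell=O(\log(nU/\epsilon))$. By (12),

$$f(\hat x)\le f_\alpha(\hat x)\le(1-\epsilon/2)f^*+\epsilon\beta^2/2\le(1-\epsilon)f^*.\qquad∎$$

## Appendix B: Proof of Theorem 4

Let $A$ be the adjacency matrix, and put $h=1/(n+1)$ and $\theta=h/(256n^3)$. The chain has the following states:

- sources $(i,s)$ for $i\in\{1,\dots,n\}$ and $s\in\{-1,0,1\}$, with reward $(i+s)h$;
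- three layers, each a copy of $\{1,\dots,n\}$, with reward $1$ in the first two layers and reward $lh$ at state $l$ of the third;
- one absorbing state, with reward $0$.

Source $(i,s)$ moves to state $j$ of the first layer with probability $\theta A_{ij}/n$. State $j$ of the first or second layer moves to state $k$ of the next layer with probability $A_{jk}/n$. All remaining probability goes to the absorbing state.

Let $\lambda\in[0,1]$ and solve (13) layer by layer. The value is $0$ at the absorbing state and $(lh-\lambda)_+$ in the third layer. In the first two layers the expression inside the maximum is nonnegative, so no truncation occurs. The value at source $(i,s)$ is therefore

$$\big((i+s)h-\lambda+\theta f_i(\lambda)\big)_+,\qquad f_i(\lambda)=\chi_i(\lambda)+\frac1{8n^3}\sum_l(A^3)_{il}\,(lh-\lambda)_+,$$

where $\chi_i$ is affine. Each step multiplies contributions by at most $1/2$. So on $[0,1]$ the function $f_i$ is 1-Lipschitz, takes values in $[0,1]$, and vanishes at $1$.

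The index of the source thus solves $G_{i,s}=(i+s)h+\theta f_i(G_{i,s})$. Consequently,

$$\big|G_{i,s}-(i+s)h-\theta f_i\big((i+s)h\big)\big|\le\theta^2.$$

Now take the second difference over $s=-1,0,1$. It annihilates affine functions. Applied to $(lh-\lambda)_+$, it gives $h$ if $l=i$ and $0$ otherwise. Since $\theta h/(8n^3)=32\theta^2$, we obtain

$$\big|G_{i,-1}-2G_{i,0}+G_{i,1}-32\theta^2(A^3)_{ii}\big|\le4\theta^2.$$

If the indices are known to within $\theta^2=\Theta(n^{-8})$, the total error is at most $8\theta^2$. Dividing by $32\theta^2$ and rounding then recovers the integer $(A^3)_{ii}$, which is twice the number of triangles through $i$. ∎
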